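\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\C}{\mathcal C}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\Nl}{\mathcal N}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Degree-One Ginzburg--Landau Vortices in Higher Dimensions:\\
Symmetry Breaking and Minimality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brezis asked whether a solution $u:\R^N\to\R^N$ of
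$-\Delta u=(1-|u|^2)u$, with $|u|\to1$ and degree $\pm1$ at infinity,
must be the radial vortex. Counterexamples were known for $N=6$ and
$N=8$, while the answer is affirmative for $N=2,3$ when
$1-|u|=O(|X|^{-2})$. We show that it is negative for every $N\geq4$:
there are infinitely many noncongruent solutions of degree one with
this decay. For every $N\geq8$ we also find a continuum of nonradial
solutions of degree one, with $|u|\to1$ and a single zero, which
minimize the energy under all compactly supported perturbations.
Both families are obtained from auxiliary operators that preserve
cones of $O(m)\times O(n)$-equivariant maps, where $N=m+n$.
The Hardy constant of $\R^m$ decides which construction applies.
\end{abstract}

\section{Introduction}

We consider entire solutions of the Ginzburg--Landau system
\begin{equation}\label{eq:GL}
-\Delta u=(1-|u|^2)u,\qquad u:\R^N\to\R^N,
\end{equation}
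whose energy on a set $\Omega$ is
\[
E(u,\Omega):=\int_\Omega e(u)\,dX,\qquad
e(u):=\frac12|\nabla u|^2+\frac14(1-|u|^2)^2 .
\]
For each $N\geq2$ there is a smooth solution $U_N(|X|)X/|X|$, the
\emph{radial vortex}, in which $U_N$ increases from $U_N(0)=0$ to
$U_N(\infty)=1$; see \cite{Brezis,Pisante}. We call $u$ and $v$
\emph{congruent} if $v(X)=Au(BX+a)$ with $A,B\in O(N)$ and
$a\in\R^N$. A solution is \emph{nonradial} if it is not congruent to
the radial vortex.

Brezis \cite[Open Problem~3]{Brezis} asked whether, for $N\geq3$, the
radial vortex is up to congruence the only solution such that
\begin{equation}\label{eq:Brezis}
|u(X)|\to1\quad\text{as }|X|\to\infty,\qquad \deg(u,\infty)=\pm1,
\end{equation}
possibly under a good rate of convergence. Here $\deg(u,\infty)$ is
the degree of $u/|u|$ on large spheres. Our purpose is to answer this
question in all dimensions $N\geq4$, and to show that for $N\geq8$
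even minimality does not restore the symmetry.

In the plane, Mironescu \cite{Mironescu} proved symmetry for
solutions of degree $\pm1$ with $\int(1-|u|^2)^2<\infty$. For $N=3$,
Millot and Pisante \cite{MP} proved it under \eqref{eq:Brezis} and
the rate $|u|=1+O(|X|^{-2})$. They also proved it for nonconstant
\emph{local minimizers} with linear energy growth. By a local
minimizer we mean a map such that $E(u+\varphi,B_R)\geq E(u,B_R)$
for all $R$ and all $\varphi\in C_c^\infty(B_R;\R^N)$. For $N\geq3$,
Pisante \cite{Pisante} showed that the radial vortex is a local
minimizer, and that it is characterized by \eqref{eq:Brezis}
together with the exact leading term of $E(u,B_R)$.

In the opposite direction, Farina \cite{Farina} found a
counterexample for $N=8$ and raised the question of the other
dimensions. Ge and Xie \cite{GeXie} treated $N=6$. These examples
separate variables, and they need a nonlinear harmonic self-map of
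$\Sph^{N-1}$ of degree $\pm1$ with constant energy density. Such
maps are supplied by special isoparametric polynomials. We know of no
earlier counterexample in another dimension, and of none that is a
local minimizer. Harmonic self-maps of degree $\pm1$ with
\emph{nonconstant} energy density are plentiful, by the work of
Bizo\'n and Chmaj \cite{BC} and Siffert \cite{Siffert}, but they do
not allow separation of variables in \eqref{eq:GL}.

Our method comes from supercritical scalar equations, where cones of
symmetric monotone functions have been effective; see Cowan and
Moameni \cite{CM} and, for entire solutions, Le \cite{Le}. We start
from the idea of Khatib, Miyagaki, and Mousavinasr \cite{KMM}. They
work in a signed cone of $O(m)\times O(n)$-invariant functions whose
two parts are ordered in opposite directions. An auxiliary linear
problem preserves the cone, the cone controls the topology of the
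solution, and a Hardy constant detects symmetry breaking. We apply
this scheme to the two blocks of a vector field. The topological
quantity to be controlled is now the degree, and fixed-point
arguments take the place of Nehari minimization.

For the statements, let
\[
N=m+n,\qquad m\geq3,\quad n\geq1,\qquad G=O(m)\times O(n).
\]
Write $X=(x,y)\in\R^m\times\R^n$ and $s=|x|$, $t=|y|$, $\rho=|X|$.
A continuous map is \emph{equivariant} if $u(gX)=gu(X)$ for all
$g\in G$. It then has the form
\begin{equation}\label{eq:ansatz}
u=(u',u'')=\Bigl(f(s,t)\frac xs,\ w(s,t)\frac yt\Bigr),
\qquad f(0,t)=w(s,0)=0,
\end{equation}
with continuous \emph{profiles} $f$ and $w$. We set
\[
\Theta_\infty(u):=\lim_{R\to\infty}R^{2-N}E(u,B_R),\qquad
\Theta_d:=\frac{d-1}{2(d-2)}\,|\Sph^{N-1}|\quad(3\leq d\leq N).
\]
The limit exists in $[0,\infty]$ for every solution, and it is
invariant under congruence.

\begin{theorem}[Nonradiality and multiplicity]\label{thm:A}
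Let $3\leq m\leq6$, $n\geq1$, and $n\neq2$. Then \eqref{eq:GL} has a
sequence of pairwise noncongruent, nonradial, equivariant solutions
$u_j$ with
\[
\deg(u_j,\infty)=1,\qquad
0\leq1-|u_j|^2\leq\frac{C_j}{|X|^2},\qquad
|\nabla u_j|\leq\frac{C_j}{|X|}.
\]
The densities $\Theta_\infty(u_j)$ increase strictly to $\Theta_m$.
\end{theorem}

Every $N\geq4$ has such a decomposition: take $m=4$ if $N=5$, and
$m=3$ otherwise. Together with \cite{Mironescu,MP}, the theorem
settles the problem for the rate $|u|=1+O(|X|^{-2})$, which is that of
the radial vortex. \emph{Under this rate, \eqref{eq:Brezis} forces
radial symmetry for $N=2,3$ and in no higher dimension.}

The remaining values of $m$ lead to solutions of a different kind.

\begin{theorem}[Nonradial minimizers]\label{thm:B}
Let $m\geq7$ and $n\geq1$. For every $c\in(0,1)$ there is an
equivariant solution $u_c$ of \eqref{eq:GL} which is a local
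minimizer, vanishes only at the origin, and satisfies
\[
\lim_{|X|\to\infty}|u_c(X)|=1,\qquad \deg(u_c,\infty)=1,\qquad
Du_c(0)=a_c\begin{pmatrix}I_m&0\\0&cI_n\end{pmatrix}
\]
with $a_c>0$. These solutions are nonradial and pairwise
noncongruent.
\end{theorem}

No symmetry is imposed on the competitors. Theorem~\ref{thm:B}
applies to every $N\geq8$, and it may be compared with the
high-dimensional counterexamples to the Bernstein and De Giorgi
problems \cite{BDG,dPKW}.

The two cases are separated by the inequality $m-1>(m-2)^2/4$, which
holds for $3\leq m\leq6$ and fails for $m\geq7$. As in J\"ager and
Kaul \cite{JK}, it says that the singular map $(x/|x|,0)$ is unstable.
When it holds, we find odd families of boundary data, of any
dimension, whose energy lies below that of the singular map. This use
of a reflection and of infinite index follows Corlette and Wald
\cite{CW}. A Borsuk--Ulam argument in the cone $f\geq0$ then gives
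entire solutions with density slightly less than $\Theta_m$. Such a
density excludes singularities at infinity, and the cone fixes the
degree.

For $m\geq7$ we order $f$ and $w$ in opposite directions. The order
yields minimality through a Hardy factorization like that of Ignat,
Nguyen, Slastikov, and Zarnescu \cite{INSZ}, and it also determines
the limits at infinity. We select the solutions by prescribing their
anisotropy at the origin, a device used for translating solitons in
\cite{HIMW}.

Section~\ref{sec:setting} introduces the two cones.
Sections~\ref{sec:signed} and~\ref{sec:ordered} construct the
solutions by means of auxiliary operators.
Section~\ref{sec:infinity} studies their behavior at infinity, and
Section~\ref{sec:final} completes the proofs of the theorems.

\section{Equivariant setting and the two cones}\label{sec:setting}

We first write the equations for the profiles and define the cones.
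We then place two known solutions in the smaller cone and recall the
monotonicity formula.

Put $V:=1-|u|^2$ and denote the components of $u$ by
$u^1,\dots,u^N$. Profiles are regarded as $G$-invariant functions on
$\R^N$. For a map of the form \eqref{eq:ansatz}, the system reads
\begin{equation}\label{eq:profiles}
-\Delta f+\frac{m-1}{s^2}f=Vf\quad(s>0),\qquad
-\Delta w+\frac{n-1}{t^2}w=Vw\quad(t>0).
\end{equation}
Eliminating $V$ gives
\begin{equation}\label{eq:wronskian}
\dv(f\nabla w-w\nabla f)
=\Bigl(\frac{n-1}{t^2}-\frac{m-1}{s^2}\Bigr)fw\qquad(s,t>0).
\end{equation}

Among continuous equivariant maps, define the \emph{signed cone}
\[
\C:=\{u:f\geq0\}.
\]
The sign of $w$ is free, so $\C$ is preserved by the involution
$\iota(u',u''):=(u',-u'')$. The \emph{ordered cone} $\K\subset\C$
consists of the maps with $f,w\geq0$ such that
\[
\begin{aligned}
&f\text{ is nondecreasing in }s\text{ and nonincreasing in }t,\\
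&w\text{ is nonincreasing in }s\text{ and nondecreasing in }t.
\end{aligned}
\]
In particular, the two profiles have opposite angular orders in the
$(s,t)$-plane. Both cones are convex and closed under locally uniform
convergence. We write $u\preceq\tilde u$ when $f\geq\tilde f$ and
$w\leq\tilde w$.

The auxiliary problems use \eqref{eq:GL} in the form
\[
-\Delta u+3u=\Nl(u),\qquad \Nl(u):=(4-|u|^2)u.
\]

\begin{lemma}\label{lem:nonlinear}
On maps with $|u|\leq1$, the operator $\Nl$ satisfies
$|\Nl(u)|\leq3$. It preserves $\C$, $\K$, and the order $\preceq$
between elements of $\K$.
\end{lemma}

\begin{proof}
The function $(4-r^2)r$ increases from $0$ to $3$ on $[0,1]$, and
$4-|u|^2>0$. This gives the bound and the claim about $\C$. On the
convex set $\{f,w\geq0,\ f^2+w^2\leq1\}$, the function $(4-f^2-w^2)f$
has nonnegative $f$-derivative and nonpositive $w$-derivative. The
same holds with $f$ and $w$ exchanged, and the other claims follow.
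\end{proof}

Our reference solutions are the cylindrical and the radial vortex,
\[
h_0:=\Bigl(U_m(s)\frac xs,\,0\Bigr),\qquad
h_1:=U_N(\rho)\frac X\rho .
\]

\begin{lemma}\label{lem:reference}
We have $h_0,h_1\in\K$ and $h_0\preceq h_1$. Moreover, $U_m'(0)>0$
and $U_N'(0)>0$.
\end{lemma}

\begin{proof}
The function $p_d(r):=U_d(r)/r$ is a smooth radial solution of
$-\Delta p_d=(1-U_d^2)p_d$ in $\R^{d+2}$. Being superharmonic, it is
nonincreasing, so $U_d'(0)=p_d(0)>0$. The first profile of $h_1$ is
$sp_N(\rho)=U_N(\rho)\,s/\rho$. The left side is nonincreasing in $t$
and the right side is nondecreasing in $s$. The second profile is
treated in the same way, so $h_1\in\K$. Clearly $h_0\in\K$.

Since $p_N'\leq0$, we have $-\Delta p_N\leq(1-U_N^2)p_N$ in
$\R^{m+2}$. In that space $q:=p_N/p_m$ satisfies
\[
\dv(p_m^2\nabla q)\geq p_mp_N(U_N^2-U_m^2).
\]
The right side is nonnegative where $q>1$, and $q\to1$ at infinity.
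The maximum principle gives $q\leq1$. Hence
$sp_N(\rho)\leq sp_N(s)\leq U_m(s)$, which proves $h_0\preceq h_1$.
\end{proof}

For a solution on $\overline B_r(a)$, put
$\Theta(u,a,r):=r^{2-N}E(u,B_r(a))$. Multiplying the equation by
$(X-a)\cdot\nabla u$ gives the Pohozaev identity
\[
r\int_{\partial B_r(a)}\bigl(e(u)-|\partial_\nu u|^2\bigr)
=(N-2)E(u,B_r(a))+\frac12\int_{B_r(a)}V^2 .
\]
With $\nabla_T$ denoting the tangential gradient, it follows that
\begin{align}
\frac d{dr}\Theta(u,a,r)
&\geq r^{2-N}\int_{\partial B_r(a)}|\partial_\nu u|^2,
\label{eq:mono}\\
(N-2)\,\Theta(u,a,r)
&\leq r^{3-N}\int_{\partial B_r(a)}
\Bigl(\frac12|\nabla_Tu|^2+\frac14V^2\Bigr).
\label{eq:boundary}
\end{align}
For an entire solution, the limit as $r\to\infty$ does not depend on
$a$. Therefore
\begin{equation}\label{eq:growth}
E(u,B_r(a))\leq\Theta_\infty(u)\,r^{N-2}
\qquad(a\in\R^N,\ r>0).
\end{equation}

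The mean of $|x|^{-2}$ over $\Sph^{N-1}$ is $(N-2)/(m-2)$.
Consequently, the singular map $u_*:=(x/s,0)$ satisfies
\begin{equation}\label{eq:singular-level}
\frac12\int_{B_1}|\nabla u_*|^2
=\frac1{2(N-2)}\int_{\Sph^{N-1}}|\nabla_Tu_*|^2=\Theta_m .
\end{equation}
If $n\geq3$, the corresponding value for $(0,\pm y/t)$ is $\Theta_n$.
Finally, solutions with $|u|\leq1$ have uniform interior bounds on
all derivatives. We use the resulting compactness without further
comment.

\section{The auxiliary operator on the signed cone}\label{sec:signed}

In this section $3\leq m\leq6$. We construct entire solutions in $\C$
whose density is less than $\Theta_m$ and whose second block
satisfies any finite number of linear conditions. The boundary data
provide the density bound, and a parity argument provides the linear
conditions.

\subsection*{Boundary data below the singular level}

\begin{lemma}\label{lem:data}
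For each $j\geq1$ there is $\theta_j<\Theta_m$ with the following
property. For all large $R$ there are smooth equivariant maps
$g_\xi:\partial B_R\to\R^N$, depending smoothly on $\xi\in\Sph^j$,
with nonnegative first profile, such that $|g_\xi|\leq1$,
$g_{-\xi}=\iota g_\xi$, and
\[
R^{3-N}\int_{\partial B_R}
\Bigl(\frac12|\nabla_Tg_\xi|^2+\frac14(1-|g_\xi|^2)^2\Bigr)
\leq(N-2)\theta_j .
\]
\end{lemma}

\begin{proof}
On the unit sphere write $s=\sin\vartheta$ and $t=\cos\vartheta$. For
$\beta\in C_c^\infty(0,\pi/2)$, let $\phi_\beta$ have profiles
$(\cos\beta(\vartheta),\sin\beta(\vartheta))$. Then
\[
|\nabla_T\phi_\beta|^2-|\nabla_Tu_*|^2
=\beta'^2+\Bigl(\frac{n-1}{t^2}-\frac{m-1}{s^2}\Bigr)\sin^2\beta .
\]
The quadratic part of the integral of this difference is a positive
multiple of
\[
Q(\beta):=\int_0^{\pi/2}
\Bigl[\beta'^2+\Bigl(\frac{n-1}{t^2}-\frac{m-1}{s^2}\Bigr)\beta^2\Bigr]
s^{m-1}t^{n-1}\,d\vartheta .
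\]
Since $m-1$ exceeds the optimal Hardy constant $(m-2)^2/4$, there is
$b\in C_c^\infty(0,\infty)$ with
\[
I:=\int_0^\infty\bigl(b'^2-(m-1)r^{-2}b^2\bigr)r^{m-1}\,dr<0 .
\]
As $\lambda\downarrow0$, we have
$Q(b(\cdot/\lambda))=\lambda^{m-2}(I+o(1))$. We can thus choose
$\beta_0,\dots,\beta_j$ with disjoint supports and $Q(\beta_i)<0$.
Fix a small $\varepsilon>0$ and put
$\beta_\xi:=\varepsilon\sum_i\xi_i\beta_i$. Then
$|\beta_\xi|\leq\pi/2$, and Taylor's formula together with
\eqref{eq:singular-level} gives
\[
\max_{\xi\in\Sph^j}\frac12\int_{\Sph^{N-1}}
|\nabla_T\phi_{\beta_\xi}|^2<(N-2)\theta_j
\]
for some $\theta_j<\Theta_m$.

Take a smooth $\chi$ with $0\leq\chi\leq1$, $\chi=0$ on $[0,1]$, and
$\chi=1$ on $[2,\infty)$. Set
$g_\xi(X):=\chi(|x|)\phi_{\beta_\xi}(X/R)$. For large $R$ we have
$g_\xi=\chi(s)u_*$ on $\partial B_R\cap\{s\leq2\}$. There the
integrand is bounded independently of $R$, and the area is
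$O(R^{n-1})$. The cutoff therefore adds at most $O(R^{2-m})=o(1)$ to
the normalized energy.
\end{proof}

\subsection*{Fixed points with linear constraints}

The following combination of the Schauder and Borsuk--Ulam theorems
turns the $j$ parameters into $j$ equations.

\begin{lemma}\label{lem:BU}
Let $\iota$ be a linear isometric involution of a Banach space, and
let $D$ be a nonempty closed convex set with $\iota D=D$. Suppose
that $T:\Sph^j\times D\to D$ and $\Lambda:D\to\R^j$ are continuous,
that $T$ has relatively compact range, and that
\[
T(-\xi,\iota u)=\iota T(\xi,u),\qquad \Lambda(\iota u)=-\Lambda(u).
\]
Then $u=T(\xi,u)$ and $\Lambda(u)=0$ for some $(\xi,u)$.
\end{lemma}

\begin{proof}
First let $D$ be compact in a finite-dimensional space $Y$, equipped
with an $\iota$-invariant scalar product. Extend $T$ and $\Lambda$ to
$u\in Y$ through the nearest-point projection onto $D$, which
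commutes with $\iota$. Let $B$ be a closed ball about $0$ containing
$D$ in its interior. For $0\leq\tau\leq1$, the map
\[
\Phi_\tau(\xi,u):=\bigl(u-\tau T(\xi,u),\
\tau\Lambda(u)+(1-\tau)(\xi_1,\dots,\xi_j)\bigr)
\]
has no zero on $\Sph^j\times\partial B$. It intertwines the free
involution $(\xi,u)\mapsto(-\xi,\iota u)$ with the involution
$(\iota,-I)$ of $Y\times\R^j$. It therefore defines a section of a
vector bundle over the compact manifold $(\Sph^j\times B)/\mathbb Z_2$,
and the rank of this bundle equals the dimension of the base. The
section $\Phi_0$ has exactly one zero, given by $u=0$ and
$\xi_0=\pm1$, and this zero is transversal. By homotopy invariance of
the number of zeros modulo two, $\Phi_1$ has a zero. At that zero
$u=T(\xi,u)\in D$.

In general, choose a finite $\iota$-invariant $\varepsilon$-net
$\{a_i\}$ in the range of $T$. The Schauder projection
\[
P(v):=\frac{\sum_i(\varepsilon-\|v-a_i\|)^+a_i}
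{\sum_i(\varepsilon-\|v-a_i\|)^+}
\]
commutes with $\iota$. Apply the first case to $PT$ on the convex
hull of the net. This gives $(\xi,u)$ with
$\|u-T(\xi,u)\|\leq\varepsilon$ and $\Lambda(u)=0$. Compactness lets
us send $\varepsilon$ to zero.
\end{proof}

\subsection*{Entire solutions}

Fix a sequence $\varphi_i\in C_c^\infty(\R^N;\R^n)$ such that the
only continuous map orthogonal to all $\varphi_i$ is zero.

\begin{proposition}\label{prop:signed}
For each $j\geq1$ there is a solution $u_j\in\C$ of \eqref{eq:GL}
with
\[
|u_j|\leq1,\qquad \Theta_\infty(u_j)<\Theta_m,\qquad
\int_{\R^N}u_j''\cdot\varphi_i=0\quad(1\leq i\leq j).
\]
\end{proposition}

\begin{proof}
Take $R$ so large that Lemma~\ref{lem:data} applies and $B_R$
contains the supports of $\varphi_1,\dots,\varphi_j$. Let
$D\subset C(\overline B_R;\R^N)$ consist of the equivariant maps with
$f\geq0$ and $|u|\leq1$. For $u\in D$, let $v=T(\xi,u)$ solve
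\[
-\Delta v+3v=\Nl(u)\quad\text{in }B_R,\qquad
v=g_\xi\quad\text{on }\partial B_R .
\]
By the $W^{2,q}$ estimates, $T$ is continuous and has relatively
compact range. Uniqueness shows that $v$ is equivariant and that
$T(-\xi,\iota u)=\iota T(\xi,u)$.

We check that $v\in D$. For a unit vector $\omega$,
Lemma~\ref{lem:nonlinear} gives $(-\Delta+3)(1-v\cdot\omega)\geq0$,
and $1-v\cdot\omega\geq0$ on the boundary. Thus $|v|\leq1$. The
component $v^1$ is odd in $x_1$. In $B_R\cap\{x_1>0\}$ it has
nonnegative source and nonnegative boundary values, so it is
nonnegative there. Hence the first profile of $v$ is nonnegative.

Apply Lemma~\ref{lem:BU} with
$\Lambda(u)=(\int u''\cdot\varphi_i)_{i\leq j}$. We obtain a solution
$u\in D$ of the system in $B_R$, smooth up to the boundary, with
$\Lambda(u)=0$ and boundary value $g_\xi$. By \eqref{eq:mono},
\eqref{eq:boundary}, and Lemma~\ref{lem:data},
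\[
\Theta(u,0,r)\leq\theta_j\qquad(0<r\leq R).
\]
The number $\theta_j<\Theta_m$ does not depend on $R$. A
subsequential limit as $R\to\infty$ has the required properties.
\end{proof}

\section{The ordered cone and local minimality}\label{sec:ordered}

We now assume $m\geq7$. Monotonicity of $f$ will give a linear
inequality that implies minimality. The same inequality will identify
the two ends of a family of auxiliary problems joining $h_0$ to
$h_1$.

\begin{lemma}\label{lem:Hardy}
Let $f>0$ be a $G$-invariant $C^2$ function on $\{s>0\}$ with
$f_s\geq0$. Suppose that $-\Delta f+(m-1)s^{-2}f\geq qf$ there, with
$q$ bounded. Then
\[
\int_{\R^N}q\eta^2\leq\int_{\R^N}|\nabla\eta|^2
\qquad(\eta\in H^1(\R^N)).
\]
\end{lemma}

\begin{proof}
Since $-\Delta s^{-2}=2(m-4)s^{-4}$, the positive function
$\psi:=s^{-2}f$ satisfies
\[
-\Delta\psi\geq q\psi+(m-7)s^{-2}\psi+4s^{-3}f_s\geq q\psi .
\]
Testing with $\eta^2/\psi$ proves the inequality for
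$\eta\in C_c^\infty(\{s>0\})$. Such functions are dense in
$H^1(\R^N)$, because $\{s=0\}$ has codimension at least two.
\end{proof}

\subsection*{The auxiliary problem on the whole space}

Let $\Gamma^d_\tau$ be the heat kernel of $\R^d$. For bounded
continuous $h$ and $\kappa>0$, the unique bounded solution of
$-\Delta v+\kappa v=h$ is
\[
(-\Delta+\kappa)^{-1}h
=\int_0^\infty e^{-\kappa\tau}\,\Gamma^N_\tau*h\,d\tau .
\]
It satisfies $|v|\leq\kappa^{-1}\sup|h|$. The kernel of this operator
and its gradient are integrable.

\begin{lemma}\label{lem:resolvent}
On bounded maps, $(-\Delta+\kappa)^{-1}$ preserves $\K$ and the order
$\preceq$.
\end{lemma}

\begin{proof}
It suffices to consider $v=\Gamma^N_\tau*u$, which is equivariant,
and its first profile. The second profile is treated by exchanging
the blocks. Let $\bar z$ be the reflection of $z\in\R^m$ in
$\{z_1=0\}$. Since $u^1$ is odd in $x_1$,
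\[
v^1(x,y)=\int_{\{z_1>0\}}
\bigl[\Gamma^m_\tau(x-z)-\Gamma^m_\tau(x-\bar z)\bigr]
\bigl(\Gamma^n_\tau*u^1(z,\cdot)\bigr)(y)\,dz .
\]
The bracket is positive for $x_1>0$. Thus nonnegativity of the
profile is preserved, and by linearity so are inequalities between
profiles. The convolution of a Gaussian with a radially nonincreasing
function is radially nonincreasing. The formula therefore also
preserves monotonicity in $t$.

If $f\geq0$ is nondecreasing in $s$, then
\[
\bigl(u'(x,y)-u'(z,y)\bigr)\cdot(x-z)
\geq\bigl(f(|x|,t)-f(|z|,t)\bigr)(|x|-|z|)\geq0 .
\]
Nonnegativity of the left side for all $x,z,y$ is preserved by
translations and averages, so it holds for $v$. Taking $x$ and $z$ on
one ray shows that the first profile of $v$ is nondecreasing in $s$.
\end{proof}

Set
\[
\D:=\{u\in\K:|u|\leq1,\ u\preceq h_1\},\qquad
h_\alpha:=(1-\alpha)h_0+\alpha h_1\quad(0\leq\alpha\leq1).
\]
The set $\D$ is convex, and it contains every $h_\alpha$ by
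Lemma~\ref{lem:reference}. Its elements have $f\geq U_N(\rho)s/\rho>0$
for $s>0$. For $0<\delta\leq1$, define
\[
T_\delta(\alpha,u):=(-\Delta+3+\delta)^{-1}
\bigl(\Nl(u)+\delta h_\alpha\bigr).
\]
Since $T_\delta(1,h_1)=h_1$, Lemmas~\ref{lem:nonlinear}
and~\ref{lem:resolvent} show that $T_\delta$ maps $[0,1]\times\D$
into $\D$. A fixed point $u=T_\delta(\alpha,u)$ solves
\begin{equation}\label{eq:forced}
-\Delta u=(V-\delta)u+\delta h_\alpha .
\end{equation}
It is smooth, and its derivatives are bounded uniformly in $\alpha$
and $\delta$.

\begin{lemma}\label{lem:ends}
If $\alpha\in\{0,1\}$, the only fixed point of
$T_\delta(\alpha,\cdot)$ in $\D$ is $h_\alpha$.
\end{lemma}

\begin{proof}
Let $u$ be a fixed point, and put $v:=u-h_\alpha$ and
$V_\alpha:=1-|h_\alpha|^2$. Since $h_\alpha$ solves \eqref{eq:GL},
\[
-\Delta v+\delta v
=\frac{V+V_\alpha}2\,v+\frac{V-V_\alpha}2\,(u+h_\alpha).
\]
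The scalar product of the last term with $v$ is
$-\frac12(V-V_\alpha)^2$. Testing with $\eta^2v$, where
$\eta:=e^{-\sqrt\delta\rho/2}$, gives
\[
\int|\nabla(\eta v)|^2+\delta\int\eta^2|v|^2
\leq\int\frac{V+V_\alpha}2\,\eta^2|v|^2+\int|\nabla\eta|^2|v|^2 .
\]
Lemma~\ref{lem:Hardy} applies to the first profile of $h_\alpha$ with
$q=V_\alpha$. By \eqref{eq:forced}, it also applies to that of $u$
with $q=V-\delta$. Averaging these two inequalities for the
components of $\eta v$, we find
\[
\frac\delta2\int\eta^2|v|^2\leq\int|\nabla\eta|^2|v|^2
=\frac\delta4\int\eta^2|v|^2 .
\]
Hence $v=0$.
\end{proof}

\subsection*{Minimizers with prescribed anisotropy}

\begin{proposition}\label{prop:ordered}
For each $c\in(0,1)$ there is a solution $u\in\D$ of \eqref{eq:GL}
with $Du(0)=a\operatorname{diag}(I_m,cI_n)$ for some $a>0$. It
satisfies $w>0$ for $t>0$ and
\begin{equation}\label{eq:stability}
\int_{\R^N}V\eta^2\leq\int_{\R^N}|\nabla\eta|^2
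\qquad(\eta\in H^1(\R^N)),
\end{equation}
and it is a local minimizer.
\end{proposition}

\begin{proof}
Put $\ell(v):=c\,\partial_{x_1}v^1(0)-\partial_{y_1}v^{m+1}(0)$. Then
\[
\ell(h_0)=cU_m'(0)>0,\qquad \ell(h_1)=(c-1)U_N'(0)<0 .
\]
Give $\D$ the topology of locally uniform convergence. By dominated
convergence, $T_\delta$ is continuous with values in
$C^1_{\rm loc}$. Its values have uniformly bounded gradients, so its
range is relatively compact in $\D$. Let $\Pi$ be the nearest-point
projection of $\R$ onto $[0,1]$. By the Schauder--Tychonoff theorem,
the map
\[
(\alpha,u)\longmapsto
\Bigl(\Pi\bigl(\alpha+\ell(T_\delta(\alpha,u))\bigr),\
T_\delta(\alpha,u)\Bigr)
\]
has a fixed point in $[0,1]\times\D$. Lemma~\ref{lem:ends} and the
signs of $\ell(h_0)$ and $\ell(h_1)$ exclude $\alpha=0$ and
$\alpha=1$. Therefore $\ell(u)=0$.

Letting $\delta\downarrow0$ along a sequence in \eqref{eq:forced}, we
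obtain a solution $u\in\D$ of \eqref{eq:GL} with $\ell(u)=0$. The
matrix $Du(0)$ commutes with $G$, so it has the stated form, and
$u\preceq h_1$ gives $a\geq U_N'(0)>0$. In particular $w\not\equiv0$.
The component $u^{m+1}$ is nonnegative and superharmonic in
$\{y_1>0\}$, hence positive there.

Lemma~\ref{lem:Hardy} with $q=V$ gives \eqref{eq:stability}. For any
$\varphi\in C_c^\infty(B_R;\R^N)$, the equation yields
\[
E(u+\varphi,B_R)-E(u,B_R)
=\frac12\int\bigl(|\nabla\varphi|^2-V|\varphi|^2\bigr)
+\frac14\int\bigl(2u\cdot\varphi+|\varphi|^2\bigr)^2 .
\]
The right side is nonnegative by \eqref{eq:stability}.
\end{proof}

\section{Behavior at infinity}\label{sec:infinity}

It remains to prove that $|u|\to1$. Membership in a cone is not
enough, as $h_0$ shows. In the signed cone we use the value of the
density, and in the ordered cone we use a barrier.

\subsection*{Decay in the signed cone}

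The first lemma is the small-energy estimate of Chen and Struwe
\cite{CS}. We include its proof, which follows Schoen \cite{Schoen}.

\begin{lemma}\label{lem:small}
There are $\eta_0,C>0$, depending only on $N$, with the following
property. If $u$ solves \eqref{eq:GL}, $|u|\leq1$, and
$\Theta(u,a,r)\leq\eta_0$, then $|\nabla u|^2+V\leq Cr^{-2}$ in
$B_{r/8}(a)$.
\end{lemma}

\begin{proof}
Write $e=e(u)$. The equation gives
\begin{equation}\label{eq:V}
-\Delta V+2|u|^2V=2|\nabla u|^2
\end{equation}
and
\[
\Delta e\geq-2V|\nabla u|^2+V^2-V^3
\geq-2|\nabla u|^4-\tfrac12V^4\geq-8e^2 .
\]
Let $X_0$ maximize $(r/2-|X-a|)^2e(X)$ on $\overline B_{r/2}(a)$. Put
$e_0:=e(X_0)$ and $2d:=r/2-|X_0-a|$. Suppose that $d^2e_0\geq1$, and
let $l:=e_0^{-1/2}\leq d$. On $B_l(X_0)$ we have $e\leq4e_0$, so
$-\Delta e\leq32\,l^{-2}e$. The mean value inequality and
\eqref{eq:mono} give
\[
1=l^2e_0\leq C\,\Theta(u,X_0,l)\leq C\,\Theta(u,X_0,r/2)
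\leq2^{N-2}C\eta_0 .
\]
This is false for small $\eta_0$. Thus $d^2e_0<1$, and
$e\leq64r^{-2}$ in $B_{r/4}(a)$.

The estimate for $V$ is trivial if $r\leq32$. Otherwise $V\leq1/2$ in
$B_{r/4}(a)$, and \eqref{eq:V} gives $-\Delta V+V\leq256r^{-2}$
there. For $b\in B_{r/8}(a)$, compare $V$ on $B_{r/8}(b)$ with
$r^{-2}(256+128N+64|X-b|^2)$. This gives $V(b)\leq Cr^{-2}$.
\end{proof}

We next rescale a solution at infinity. In general energy may
concentrate in codimension two, as described by Lin and Wang
\cite{LW}. Here equivariance excludes this when $n\neq2$.

\begin{proposition}\label{prop:blowdown}
Let $m\geq3$ and $n\neq2$. Let $u\in\C$ solve \eqref{eq:GL}, with
$|u|\leq1$ and $\Theta_\infty(u)<\infty$.
\begin{enumerate}
\item[(i)] If $w\equiv0$, then $\Theta_\infty(u)=\Theta_m$.
\item[(ii)] Suppose that $\Theta_\infty(u)\neq\Theta_m$ and, if
$n\geq3$, that $\Theta_\infty(u)\neq\Theta_n$. Then
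$\rho^2(|\nabla u|^2+V)$ is bounded on $\R^N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\lambda_k\to\infty$, and set
\[
v_k(X):=u(\lambda_kX),\qquad
\mu_k:=\lambda_k^2\,e(u)(\lambda_kX)\,dX .
\]
By \eqref{eq:growth}, along a subsequence $\mu_k$ converges weakly to
a $G$-invariant Radon measure $\mu$, and $v_k\to\phi$ weakly in
$H^1_{\rm loc}$ and almost everywhere. The limit $\phi$ is
equivariant, has nonnegative first profile, and satisfies $|\phi|=1$.
By \eqref{eq:mono}, the function $\rho^{2-N}|\partial_\rho u|^2$ is
integrable, so $\phi$ is homogeneous of degree zero. Moreover,
\begin{equation}\label{eq:mu}
\mu(B_r)=\Theta_\infty(u)\,r^{N-2},\qquad
\mu(B_r(a))\leq\Theta_\infty(u)\,r^{N-2}.
\end{equation}

We first show that no energy is lost. Consider the closed
$G$-invariant set
\[
\Sigma:=\{a:\mu(\overline B_r(a))\geq\eta_0r^{N-2}
\text{ for all }r>0\}.
\]
Near each point outside $\Sigma$, Lemma~\ref{lem:small} gives a bound
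\begin{equation}\label{eq:local-bound}
|\nabla v_k|^2+\lambda_k^2(1-|v_k|^2)\leq C
\end{equation}
for all large $k$. Then $\Delta v_k$ is bounded and the potential
part of $\mu_k$ tends to zero. Hence, outside $\Sigma$, we have
$v_k\to\phi$ in $C^1_{\rm loc}$ and $\mu=\frac12|\nabla\phi|^2dX$.

Suppose that $\Sigma$ contained an orbit of dimension $N-2$. For
small $r$, there would be at least $c_0r^{2-N}$ disjoint closed balls
of radius $r$ centered on this orbit, with $c_0>0$. Their total
measure would be at least $c_0\eta_0$. But they lie in a spherical
shell of width $2r$, whose measure is $O(r)$ by \eqref{eq:mu}. So
there is no such orbit, and
\begin{equation}\label{eq:Sigma}
\Sigma\subset\{s=0\}\quad\text{if }n=1,\qquad
\Sigma\subset\{s=0\}\cup\{t=0\}\quad\text{if }n\geq3.
\end{equation}
These subspaces have codimension at least three. A bounded part of
$\Sigma$ is thus covered by $O(r^{3-N})$ balls of radius $r$, and
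\eqref{eq:mu} gives $\mu(\Sigma)=0$. Therefore
\begin{equation}\label{eq:identity}
\mu=\frac12|\nabla\phi|^2\,dX,\qquad
\Theta_\infty(u)=\frac12\int_{B_1}|\nabla\phi|^2 .
\end{equation}
If $w\equiv0$, then $\phi=u_*$, and (i) follows from
\eqref{eq:singular-level}.

Now assume the hypotheses of (ii). We claim that $\Sigma\subset\{0\}$.
For $s,t>0$, write the profiles of $\phi$ as $(\cos\beta,\sin\beta)$,
where $\beta$ is a $C^1$ function of $\zeta:=\log(t/s)$ with values
in $[-\pi/2,\pi/2]$. Then
\begin{equation}\label{eq:gradphi}
|\nabla\phi|^2=\frac{\dot\beta^2+(m-1)\cos^2\beta}{s^2}
+\frac{\dot\beta^2+(n-1)\sin^2\beta}{t^2}.
\end{equation}
The scale-invariant identity \eqref{eq:wronskian} passes to the limit
and becomes
\[
\ddot\beta-A\dot\beta+B\sin\beta\cos\beta=0,
\]
where
\[
A:=\frac{(m-2)t^2-(n-2)s^2}{\rho^2},\qquad
B:=\frac{(m-1)t^2-(n-1)s^2}{\rho^2}.
\]
Every unit interval contains a point where $|\dot\beta|\leq\pi$.
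Gronwall's inequality and the equation then bound the first three
derivatives of $\beta$ on $\R$.

As $\zeta\to\infty$, we have $A\to m-2>0$ and $B\uparrow m-1$. For
large $\zeta$, the bounded function $P:=\dot\beta^2+B\sin^2\beta$
therefore satisfies
\[
\dot P=2A\dot\beta^2+\dot B\sin^2\beta\geq\dot\beta^2 .
\]
Since $\Theta_\infty(u)\neq\Theta_m$, we have $\beta\not\equiv0$.
Uniqueness for the initial value problem gives $P>0$ for large
$\zeta$. Thus $P$ has a positive limit, and $\dot\beta^2$ is
integrable at $+\infty$. The derivative bounds imply $\dot\beta\to0$
and then $\ddot\beta\to0$. It follows that $\sin\beta\cos\beta\to0$,
while $\sin^2\beta$ has a positive limit. Hence $\cos\beta\to0$.

By \eqref{eq:gradphi}, $s^2|\nabla\phi|^2\to0$ at every point
$a\neq0$ of $\{s=0\}$. Since $\int_{B_r(a)}s^{-2}=Cr^{N-2}$,
identity \eqref{eq:identity} gives $a\notin\Sigma$. If $n\geq3$, then
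$\cos\beta\not\equiv0$, because $\Theta_\infty(u)\neq\Theta_n$. The
same argument, with the blocks exchanged and $\beta$ replaced by
$\pi/2-\beta$, excludes the nonzero points of $\{t=0\}$. In view of
\eqref{eq:Sigma}, the claim is proved.

Finally, suppose that $\rho^2(|\nabla u|^2+V)\to\infty$ along points
$X_k$. Then $\lambda_k:=|X_k|\to\infty$. By the claim,
\eqref{eq:local-bound} holds on the whole unit sphere along a
subsequence. Evaluating it at $X_k/\lambda_k$ gives a contradiction.
\end{proof}

\subsection*{Limits in the ordered cone}

Here the difficulty lies along the subspace $x=0$, where a vortex
core could persist as $t\to\infty$. The opposite orders of $f$ in its
two variables give the signs needed to exclude this.

\begin{proposition}\label{prop:limit}
The solution in Proposition~\ref{prop:ordered} satisfies $|u|\to1$ as
$\rho\to\infty$.
\end{proposition}

\begin{proof}
If $s\to\infty$ with $t$ bounded, then $f\geq U_N(\rho)s/\rho\to1$.

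Suppose next that $s_k,t_k\to\infty$. By \eqref{eq:profiles}, the
profiles translated by $(s_k,t_k)$ subconverge to a nonnegative
solution of the Ginzburg--Landau system in $\R^2$. Its components are
bounded superharmonic functions in the plane, so they are constant.
The limit thus has modulus $0$ or $1$. In the first case $V$ would be
close to $1$ on arbitrarily large balls of $\R^N$, contrary to
\eqref{eq:stability}. Hence
\begin{equation}\label{eq:diagonal}
|u|\to1\qquad\text{as }\min\{s,t\}\to\infty .
\end{equation}

It remains to let $t\to\infty$ with $s$ bounded. We have
$f\downarrow F(s)$ and $w\uparrow W(s)>0$, where $F$ is nondecreasing
and $W$ is nonincreasing. The convergence is locally uniform, and
$(F(s)x/s,W(s))$ is a smooth solution of the Ginzburg--Landau system
on $\R^m$. If $F\equiv0$, then \eqref{eq:diagonal} gives
$W(\infty)=1$, so $W\equiv1$ and the proof is complete.

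Assume that $F\not\equiv0$. The strong maximum principle and Hopf's
lemma give $F>0$ on $(0,\infty)$ and $F'(0)>0$. The equations for $F$
and $W$ show that $p:=W/F$ satisfies
\[
-s^{m-1}F^2p'=(m-1)\int_0^sr^{m-3}F(r)^2p(r)\,dr .
\]
Thus $p$ is decreasing. We bound $p(r)$ below by $p(s)$ in the
integral and use that $F$ has a positive limit. This gives
\[
\liminf_{s\to\infty}\frac{-sp'(s)}{p(s)}\geq\frac{m-1}{m-2}>2-\gamma,
\qquad\gamma:=1-\frac1m .
\]
Consequently,
\begin{equation}\label{eq:p}
s^2p(s)=o(s^\gamma)\quad(s\to\infty),\qquad
s^2p(s)=O(s)\quad(s\to0).
\end{equation}

The quotient $z:=w/f$ satisfies $0<z\leq p(s)$ for $s,t>0$. By
\eqref{eq:wronskian},
\[
Lz:=-\Delta z-\frac2f\nabla f\cdot\nabla z
+\Bigl(\frac{n-1}{t^2}-\frac{m-1}{s^2}\Bigr)z=0 .
\]
Consider $\psi:=s^{-2}(t^\gamma+\varepsilon\rho^\gamma)$. Since
$\psi_s\leq0\leq f_s$ and $f_t\leq0\leq\psi_t$, we have
$\nabla f\cdot\nabla\psi\leq0$. Using $m\geq7$, a direct computation
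gives
\[
s^2L\psi\geq(1-\gamma)(\gamma+n-1)\,t^{\gamma-2}
-\varepsilon\gamma(\gamma+N-6)\,\rho^{\gamma-2}.
\]
As $t\leq\rho$, we may fix $\varepsilon>0$ so small that $L\psi>0$ in
the open quadrant.

The quotient $z/\psi$ vanishes for $t=0$ and is at most
$s^2p(s)/(\varepsilon\rho^\gamma)$. By \eqref{eq:p}, it tends to zero
uniformly as $s\to0$ and as $\rho\to\infty$. It therefore attains a
positive maximum $M$ at a point with $s,t>0$. There $z-M\psi$ has a
maximum equal to zero, so $L(z-M\psi)\geq0$. This contradicts
$L(z-M\psi)=-ML\psi<0$.
\end{proof}

\section{Degree, nonradiality, and multiplicity}\label{sec:final}

We can now compute the degree from the cone condition. The solutions
are distinguished by their densities in the first family and by their
differentials at the origin in the second.

\begin{lemma}\label{lem:degree}
If $u\in\C$ and $|u|\to1$ at infinity, then $u$ or $\iota u$ has
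degree one at infinity.
\end{lemma}

\begin{proof}
On a large sphere put $s=R\sin\vartheta$ and $t=R\cos\vartheta$.
Since $f\geq0$, the profiles of $u/|u|$ are $(\cos\beta,\sin\beta)$
for a continuous $\beta:[0,\pi/2]\to[-\pi/2,\pi/2]$. By
\eqref{eq:ansatz}, $\beta(0)=\pm\pi/2$ and $\beta(\pi/2)=0$. Replacing
$u$ by $\iota u$ if necessary, we have $\beta(0)=\pi/2$. Linear
interpolation between $\beta$ and $\pi/2-\vartheta$ keeps both
endpoint values. It thus defines a homotopy from $u/|u|$ to $X/R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $u_j$ be given by Proposition~\ref{prop:signed}. Any subsequence
has a further subsequence converging in $C^2_{\rm loc}$ to a solution
$u\in\C$ with $|u|\leq1$ and $\Theta_\infty(u)\leq\Theta_m$. The
block $u''$ is orthogonal to every $\varphi_i$, so it vanishes. By
Proposition~\ref{prop:blowdown}(i), $\Theta_\infty(u)=\Theta_m$.
Along this subsequence, \eqref{eq:mono} gives
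\[
\liminf_j\Theta_\infty(u_j)\geq\lim_j\Theta(u_j,0,r)=\Theta(u,0,r)
\qquad(r>0).
\]
Letting $r\to\infty$, we conclude that $\Theta_\infty(u_j)\to\Theta_m$.

Since $\Theta_\infty(u_j)<\Theta_m$ for all $j$, we can pass to a
subsequence with strictly increasing densities. Its terms are
pairwise noncongruent. After discarding at most two of them, none is
congruent to the radial vortex and, when $n\geq3$, none has density
$\Theta_n$. Proposition~\ref{prop:blowdown}(ii) gives the decay
estimates. By Lemma~\ref{lem:degree}, we obtain degree one after
replacing $u_j$ by the solution $\iota u_j$ where necessary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $u_c$ be given by Proposition~\ref{prop:ordered}. It is a local
minimizer with the required differential, and $|u_c|\to1$ by
Proposition~\ref{prop:limit}. For $X\neq0$,
\[
u_c(X)\cdot X=sf+tw>0 .
\]
Thus the origin is its only zero and its degree is one. The ratio of
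the smallest to the largest singular value of the differential at the
zero is invariant under congruence. This ratio is $c$ for $u_c$ and
$1$ for the radial vortex.
\end{proof}

\begin{remark}
Two related questions are not decided here. One is the case $N=3$ of
\eqref{eq:Brezis} with no rate of convergence. The other is whether
nonradial local minimizers satisfying \eqref{eq:Brezis} exist for
$4\leq N\leq7$. We claim no decay rate in Theorem~\ref{thm:B}.
\end{remark}

Dimension eight is the first in which both theorems apply.

\begin{example}
Let $N=8$. The decompositions $(m,n)=(3,5)$, $(4,4)$, and $(5,3)$
give three sequences of degree-one solutions with
$1-|u|=O(|X|^{-2})$. Their densities, divided by $|\Sph^7|$, tend to
$1$, $3/4$, and $2/3$, whereas the value for the radial vortex is
$7/12$. The decomposition $(m,n)=(7,1)$ gives a continuum of axially
symmetric, nonradial local minimizers.
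\end{example}

\end{document}
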